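\documentclass[reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{teo}{Theorem}
\renewcommand{\theteo}{\Alph{teo}}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{Law of Large Numbers and Sub-Ballisticity for Random Walks with Local Self-Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a strong law of large numbers for every nearest-neighbor walk on $\Z^d$ whose transition probabilities are positive and are determined by its own past near its current position. There are at most two non-zero limiting velocities, and at most one if $d\geq 3$. If $d\geq 2$ and the rule has the symmetries of the lattice, the speed is zero, with exponential bounds. This covers the true self-avoiding walk of Amit, Parisi and Peliti started from zero local times, and vertex-reinforced walks with arbitrary weights.
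\end{abstract}

\section{Introduction}\label{intro}

Let $X=(X_n)_{n\geq 0}$ be a nearest-neighbor walk on $\Z^d$ with $X_0=0$, which chooses each step by inspecting the trace that it has left nearby. We ask whether such a walk has a velocity, and whether this velocity can be non-zero when the mechanism prefers no direction.

Write $\|\cdot\|$ for the $\ell^1$-norm and $\cE$ for the set of unit vectors of $\Z^d$. All paths are nearest-neighbor paths. A \emph{rule} $p$ assigns to each finite path $w=(w_0,\dots,w_n)$ a probability vector $p(\cdot\,|\,w)$ on $\cE$. The law $P$ of the walk is given by
$$P[X_{n+1}=X_n+e\mid\F_n]=p(e\,|\,X_0,\dots,X_n),\qquad e\in\cE,$$
where $\F_n=\sigma(X_0,\dots,X_n)$. Two conditions are in force throughout.
\begin{enumerate}
\item[Lo)] There is an integer $R\geq 1$ such that $p(\cdot\,|\,w)$ depends only on the \emph{local history} of $w$. This is the list, in chronological order, of the pairs
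$$(w_k-w_n,\;w_{k+1}-w_k)\qquad\text{with $0\leq k<n$ and $\|w_k-w_n\|\leq R$}.$$
\item[Po)] $p(e\,|\,w)>0$ for all $e$ and $w$.
\end{enumerate}
The rule may thus use the number and the order of all earlier steps in a neighborhood of the walker, in an arbitrary way. It need not be monotone, and its entries need not be bounded away from zero.

The main examples are built from the local times $N_w(x)=\sharp\{k\leq n:w_k=x\}$. For a weight function $f:\{0,1,\dots\}\to(0,\infty)$, let
\begin{equation}\label{site}
p(e\,|\,w)=\frac{f(N_w(w_n+e))}{\sum_{e'\in\cE}f(N_w(w_n+e'))}\,.
\end{equation}
The choice $f(k)=\exp(-\beta k)$ with $\beta>0$ is the \emph{true self-avoiding walk} of \cite{APP}. Increasing weights give the \emph{vertex-reinforced} walks surveyed by \cite{Pem}. Counting crossings of edges instead of visits to sites gives the corresponding edge models. Conditions Lo) and Po) also hold for the averaged law of a walk in an i.i.d.\ environment, or among i.i.d.\ stacks of cookies, when all jump probabilities are positive. Indeed, the conditional law of the environment at the current site depends only on the steps already taken from that site.

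For $d\geq 2$, what is known about such walks depends on special structure. The true self-avoiding walk is predicted to be diffusive, up to a logarithmic factor when $d=2$. In $d=1$, \cite{Tot} proved a limit theorem for the edge version. For a continuous-time version in $d\geq 3$, \cite{HTV} obtained a law of large numbers and diffusive bounds, but only when the initial local times are sampled from a particular stationary gradient field. They point out that this does not describe the walk started from zero local times. As far as we know, even $X_n/n\to0$ has remained open for the original model, in every dimension $d\geq2$. Other results are perturbative, such as the expansion of \cite{HH} and the high-dimensional theorem of \cite{EK} on once-reinforcement.

Much more is known in i.i.d.\ environments. There, \cite{SZ} and \cite{Zer} proved a law of large numbers with at most two limiting velocities; see \cite{KZ} for cookie walks. Two opposite velocities were excluded by \cite{ZM} for $d=2$ and by \cite{Ber} for $d\geq5$. For $d\geq3$ they are now excluded by the directional zero--one law of \cite{OAI}. Finally, \cite{Var} proved an averaged large deviation principle and described the zeros of its rate function. \cite{RA} extended this approach to uniformly elliptic non-Markovian walks, including some reinforced ones, under a regularity condition on the dependence on the past.

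We show that Lo) and Po) alone suffice for a law of large numbers. Section~\ref{results} contains the statements. Section~\ref{crossings} turns fast crossings of large slabs into ballistic motion, and deduces the law of large numbers and the exponential bounds. Section~\ref{renewal} decomposes a ballistic walk into independent blocks. Section~\ref{opposite} uses these blocks to rule out two opposite velocities when $d\geq3$.

\section{Main results}\label{results}

All our statements are in terms of the set of \emph{attainable velocities}
$$\V=\big\{v\in\R^d\setminus\{0\}:\;P[X_n/n\to v]>0\big\}.$$

\begin{teo}[Law of large numbers]\label{LLN}
Let $d\geq1$.
\begin{enumerate}
\item[a)] The set $\V$ has at most two elements. If it has two, each is a negative multiple of the other.
\item[b)] Almost surely, $X_n/n$ converges to a point of $\V\cup\{0\}$.
\end{enumerate}
\end{teo}

A velocity outside the segment spanned by $\V\cup\{0\}$ is moreover exponentially unlikely.

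\begin{teo}[Exponential bounds]\label{EXP}
Let $d\geq1$ and $\ell\in\R^d\setminus\{0\}$, and let $a>\ell\cdot v$ for all $v\in\V\cup\{0\}$. Then there are $c,C\in(0,\infty)$ such that, for all $n$,
$$P\Big[\max_{m\leq n}\,\ell\cdot X_m\geq an\Big]\leq C\exp(-cn).$$
\end{teo}

Both theorems are proved in Section~\ref{crossings}. We take from \cite{Var} the idea that a velocity with zero exponential cost produces a stationary law for the path seen from the walker. We construct this law at first-passage times. At those times only the recent past is near the walker, and so neither uniform ellipticity nor regularity of the rule is needed.

\begin{teo}[Uniqueness of the velocity]\label{UNI}
If $d\geq3$, then $\V$ has at most one element.
\end{teo}

For i.i.d.\ environments, Theorem~\ref{UNI} is contained in the result of \cite{OAI}, which we do not use. Our proof, in Section~\ref{opposite}, starts like that of \cite{Ber} from a backward path and an independent path with the opposite velocity. It does not require the two paths to avoid each other forever. It suffices that the probabilities of avoidance are not summable.

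We call a signed permutation $g$ of the coordinates a \emph{symmetry} of the rule if $p(ge\,|\,gw)=p(e\,|\,w)$ for all $e$ and $w$.

\begin{coro}[Sub-ballisticity]\label{SUB}
Assume either that $d\geq2$ and every signed permutation is a symmetry, or that $d\geq3$ and $x\mapsto-x$ is a symmetry. Then $X_n/n\to0$ almost surely, and for every $\varepsilon>0$ there are $c,C\in(0,\infty)$ such that, for all $n$,
$$P\Big[\max_{m\leq n}\|X_m\|\geq\varepsilon n\Big]\leq C\exp(-cn).$$
In particular, this holds for \eqref{site} with every weight function $f$ and every $d\geq2$, and hence for the true self-avoiding walk with every $\beta>0$.
\end{coro}

This is the analogue, for walks generated step by step, of the theorem of \cite{DH} on the uniform self-avoiding walk.

Two examples show the limits of these statements. Symmetric rules on $\Z$ can be ballistic, a phenomenon studied by \cite{ETW}. For instance, if the walk steps with probability $2/3$ in the direction in which it first entered its current site, then $\V=\{-1/3,1/3\}$. So Corollary~\ref{SUB} fails for $d=1$.

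Next, the limit $0$ can coexist with a non-zero limit in every dimension. With $R=2$, the local history tells whether the walker is at its starting point $0$ or at $e_1$. At these two sites, let the walk leave the edge $\{0,e_1\}$ with a probability that is summable in the number of visits, and elsewhere let it be a biased simple random walk. Then both trapping and ballistic escape have positive probability.

We do not know whether Theorem~\ref{UNI} holds for $d=2$, and we obtain no rate in the convergence $X_n/n\to0$.

\section{Fast crossings and law of large numbers}\label{crossings}

We first record what locality gives. A \emph{past} is a finite or left-infinite path that ends at the origin and visits no site infinitely often. Paths are translated whenever they are concatenated or used as pasts. Any finite extension of a past $w$ has the same local history as one of its finite final segments. The rule therefore defines the law $P_w$ of a walk that starts at the origin and continues $w$. For a finite path $\xi$, we write $P_w[\xi]$ for the probability that this walk begins with $\xi$. It is positive by Po). Condition Lo) has the following consequence.
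\begin{enumerate}
\item[(L)] Let $w'$ be a final segment of $w$. Call \emph{old} the starting points of those steps of $w$ that do not belong to $w'$. If $\xi$ stays at distance greater than $R$ from all old points, except possibly at its last time, then $P_w[\xi]=P_{w'}[\xi]$. Hence $P_w$ and $P_{w'}$ agree on every event whose paths stay at distance greater than $R$ from all old points forever.
\end{enumerate}

\begin{lemma}\label{transfer}
Let $w$ be a past. Let $A$ be an event whose paths come within distance $R$ of $w$ at only finitely many times. Then $P_w[A]>0$ if and only if $P[A]>0$.
\end{lemma}

\begin{proof}
For a path $\eta$ with $m$ steps, let $A_\eta$ consist of the paths in $A$ that begin with $\eta$ and stay at distance greater than $R$ from $w$ at all times $n\geq m$. Applying (L) to the pasts $w\eta$ and $\eta$ gives
$$P_w[A_\eta]/P_w[\eta]=P[A_\eta]/P[\eta].$$
The event $A$ is the countable union of the $A_\eta$.
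\end{proof}

For $\ell\in\R^d$ with $\max_i|\ell_i|=1$ and integers $j\geq0$, let
$$T_j=\inf\{n\geq0:\;\ell\cdot X_n\geq j\}.$$
A step raises $\ell\cdot X$ by at most one. So, as long as these times are finite, they are strictly increasing and
\begin{equation}\label{ladder}
j\leq\ell\cdot X_{T_j}<j+1,\qquad \ell\cdot X_n<j\quad\text{for $n<T_j$}.
\end{equation}
The following proposition is the main step.

\begin{prop}\label{fast}
Suppose that $M>0$ and
$$\limsup_{k\to\infty}\frac1k\log P[T_k\leq Mk]=0.$$
Then there is $v\in\V$ with $\ell\cdot v\geq1/M$, and every other element of $\V$ is a negative multiple of $v$.
\end{prop}

\begin{proof}
We let $k\to\infty$ along a subsequence on which $H_k=-\log P[T_k\leq Mk]$ is $o(k)$. Set $Q_k=P[\,\cdot\mid T_k\leq Mk]$. Let $q_n$ and $p_n$ be the conditional laws of $X_{n+1}-X_n$ given $\F_n$, under $Q_k$ and $P$ respectively. The relative entropy of $Q_k$ with respect to $P$ equals $H_k$, so the chain rule gives
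\begin{equation}\label{chain}
\sum_{n\geq0}E_{Q_k}\big[H(q_n\,|\,p_n)\big]=H_k.
\end{equation}

\emph{Step 1: a stationary path.}
For $0\leq j<k$, let $\xi_j$ be the word of steps taken between $T_j$ and $T_{j+1}$. For all other $j\in\Z$, let $\xi_j$ be a fixed one-letter word. Let $J$ be uniform on $\{0,\dots,k-1\}$ and independent of $X$, and let $\mu_k$ be the law of $(\xi_{J+i})_{i\in\Z}$ under $Q_k$. The set of non-empty words is countable, and we give it the discrete topology.

Under $\mu_k$, every coordinate has mean length at most $M+1$, and coordinate $0$ has mean length at most $M$. Hence a subsequence of $(\mu_k)$ converges weakly to a probability measure $\mu$. This measure is shift invariant, because the laws of $J$ and $J+1$ are at total variation distance $1/k$. By Fatou's lemma, its words have mean length at most $M$.

Concatenate the words of a sample from $\mu$ to a path $(Y_t)_{t\in\Z}$. Let $\tau_i$ be the time at which word $i$ begins, with $\tau_0=0$ and $Y_0=0$. Events that depend on finitely many words pass to the limit. So \eqref{ladder} yields, $\mu$-almost surely and for all $i\in\Z$,
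\begin{equation}\label{ladder2}
\ell\cdot Y_{\tau_i}>i-1,\qquad\ell\cdot Y_t<i+1\quad\text{for $t\leq\tau_i$}.
\end{equation}

By the ergodic theorem, $\tau_i/i\to\theta$ and $Y_{\tau_i}/i\to U$, with the same random limits for $i\to\infty$ and $i\to-\infty$. Here $\theta\geq1$ and $E_\mu\theta\leq M$, and $\ell\cdot U=1$ by \eqref{ladder2}. Since $(\tau_{i+1}-\tau_i)/i\to0$, we obtain
\begin{equation}\label{V}
\lim_{t\to\infty}\frac{Y_t}{t}=\lim_{t\to-\infty}\frac{Y_t}{t}=V,\qquad\text{where $V=U/\theta$ and $\ell\cdot V=1/\theta$}.
\end{equation}
In particular, $(Y_s)_{s\leq0}$ is almost surely a past.

\emph{Step 2: the stationary path obeys the rule.}
Fix $t\geq0$, $e\in\cE$, $m\geq t+R+1$, and a function $\Phi$ of $(Y_s)_{-m\leq s\leq t}$ with $|\Phi|\leq1$. Consider
$$G=\Phi\cdot\Big(1\{Y_{t+1}-Y_t=e\}-p\big(e\,\big|\,(Y_s)_{\tau_{-m}\leq s\leq t}\big)\Big).$$
This is a bounded function of the words with indices $-m,\dots,t$, so $E_{\mu_k}G\to E_\mu G$.

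Suppose that $J=j$ with $m\leq j<k-t$, and put $n=T_j+t$. Then $\ell\cdot X_n\geq j-t$, while $\ell\cdot X<j-m$ before time $T_{j-m}$. The steps made before $T_{j-m}$ thus do not enter the local history at time $n$. Consequently
$$G=\Phi\cdot\big(1\{X_{n+1}-X_n=e\}-p_n(e)\big),$$
where $n$ is a stopping time and $\Phi$ is $\F_n$-measurable. It follows that
$$|E_{\mu_k}G|\leq\frac{m+t}{k}+\frac1k\sum_{j<k}E_{Q_k}\big|q_{T_j+t}(e)-p_{T_j+t}(e)\big|\leq\frac{m+t}{k}+\sqrt{\frac{H_k}{k}}\,.$$
The last bound uses the inequalities of Pinsker and Cauchy--Schwarz, together with \eqref{chain} and the fact that the times $T_j+t$ are distinct. Hence $E_\mu G=0$.

By \eqref{ladder2}, the path $(Y_s)_{\tau_{-m}\leq s\leq t}$ has the same local history as $(Y_s)_{s\leq t}$. As $t$, $e$, $m$ and $\Phi$ were arbitrary, the conditional law of $(Y_t)_{t\geq0}$ given $(Y_s)_{s\leq0}=w$ is $P_w$.

\emph{Step 3: comparison of velocities.}
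By \eqref{V}, $V$ is a function of the past. Moreover, $\theta\leq M$ with positive probability. We can therefore fix an infinite past $w$ and a vector $v$ such that
$$\ell\cdot v\geq1/M,\qquad \lim_{s\to\infty}w_{-s}/s=-v,\qquad P_w[X_n/n\to v]=1.$$
Let $v'\neq0$ be any vector that is not a negative multiple of $v$. A path with velocity $v'$ comes within distance $R$ of $w$ only finitely often, since otherwise $v'/\|v'\|=-v/\|v\|$. By Lemma~\ref{transfer}, $v'\in\V$ if and only if $P_w[X_n/n\to v']>0$. This holds exactly when $v'=v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LLN}\,a)]
Let $u\in\V$ and $\ell=u/\max_i|u_i|$. On the event $\{X_n/n\to u\}$ we have $T_k/k\to1/(\ell\cdot u)$. So Proposition~\ref{fast} applies with $M=2/(\ell\cdot u)$. The vector $v$ that it provides satisfies $u\cdot v>0$, and must therefore equal $u$. Thus any two distinct elements of $\V$ are negative multiples of each other, and there cannot be three of them.
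\end{proof}

\begin{proof}[Proof of Theorem~\ref{EXP}]
We may assume that $\max_i|\ell_i|=1$. Choose $a'<a$ such that $a'>\ell\cdot v$ for all $v\in\V\cup\{0\}$. By Proposition~\ref{fast}, $P[T_k\leq k/a']$ decays exponentially in $k$. For large $n$ and $k=\lfloor an\rfloor$, the event in the theorem is contained in $\{T_k\leq k/a'\}$.
\end{proof}

For the almost sure convergence we take $\ell=e\in\cE$, and call $e\cdot x$ the \emph{level} of $x$. Given $v\in\V$ with $e\cdot v>0$, define
$$D=\{e\cdot X_n\geq0\text{ for all $n$, and }X_n/n\to v\}.$$
We claim that
\begin{equation}\label{escape}
P_w[D]>0\qquad\text{for every finite past $w$}.
\end{equation}
Indeed, for large $m$ the event $\{\inf_ne\cdot X_n\geq-m,\;X_n/n\to v\}$ has positive $P$-probability. By Lemma~\ref{transfer}, it also has positive probability after the past that consists of $w$ followed by $m$ steps $e$. This gives \eqref{escape}.

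For $j\geq R$ with $T_j<\infty$, let $\eta_j$ be the portion of $X$ between $T_{j-R}$ and $T_j$. All earlier steps start below level $j-R$. Hence (L) shows the following.
\begin{enumerate}
\item[(H)] Given $\F_{T_j}$, the walk after time $T_j$ has the same probabilities as under $P_{\eta_j}$, for all events that keep it at levels at least $j$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{LLN}\,b)]
For $e\in\cE$, let $A_e=\{\limsup_ne\cdot X_n/n>0\}$. Outside the union of these events, $X_n/n\to0$.

Suppose that $P[A_e]>0$. On $A_e$ we have $\liminf_kT_k/k<\infty$. By the Borel--Cantelli lemma, $\sum_kP[T_k\leq Mk]=\infty$ for some $M$. Proposition~\ref{fast} then gives $v\in\V$ with $e\cdot v>0$.

On $A_e$ we also have $\liminf_j(T_j-T_{j-R})<\infty$, since otherwise $T_k/k\to\infty$. So, up to translation, some finite path $\eta$ occurs as $\eta_j$ for infinitely many $j$. For each such $j$, (H) and \eqref{escape} give
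$$P[X_n/n\to v\mid\F_{T_j}]\geq P_\eta[D]>0.$$
By L\'evy's zero--one law, $X_n/n\to v$ almost surely on $A_e$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{SUB}]
Every symmetry maps $\V$ onto itself. If $d\geq2$, the orbit of a non-zero vector under all signed permutations does not lie on a line. In the first case, Theorem~\ref{LLN}\,a) therefore gives $\V=\emptyset$. In the second case $\V=-\V$, and $\V=\emptyset$ follows from Theorem~\ref{UNI}, which is proved below. Now apply Theorem~\ref{LLN}\,b), and Theorem~\ref{EXP} with $\ell\in\cE$ and $a=\varepsilon/d$.
\end{proof}

\section{Renewal structure}\label{renewal}

Throughout this section we fix $v\in\V$ and $e\in\cE$ with $e\cdot v>0$, and keep the notation $T_j$ and $D$. We use regeneration times in the sense of \cite{SZ}, each preceded by a straight run as in \cite{CZ}. They are organized like the irreducible bridges of \cite{Kes}.

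Let $\gamma$ be the past made of $R$ steps $e$, indexed by the times $-R,\dots,0$. Let $\xi$ be a finite or infinite path from the origin that stays at non-negative levels. A time $t\geq1$ is a \emph{cut time} of $\xi$ if, with $k=e\cdot\xi_t$,
\begin{enumerate}
\item[i)] $\gamma\xi$ reaches level $k-R$ for the first time at time $t-R$, and
\item[ii)] $\xi$ stays at levels at least $k$ from time $t$ on.
\end{enumerate}
Condition i) forces the last $R$ steps of $\gamma\xi$ before time $t$ to equal $e$.

A \emph{block} is a finite such path $b$ whose final time is a cut time. Its \emph{height} $L(b)\geq1$ is its final level, and its \emph{duration} is its number of steps. A block stays between levels $0$ and $L(b)$, and visits level $L(b)$ only at its end. The only block of height one is the single step $e$, which we call the \emph{unit block}.

If $b$ is a block, then $\gamma b$ ends with a translate of $\gamma$, and all its other steps start below level $L(b)-R$. This has two consequences.

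First, the cut times of a concatenation of blocks are exactly those of its factors, and splitting a block at an earlier cut time gives two blocks. So every block factors uniquely into \emph{irreducible} blocks, which have no cut time before their end.

Second, by (L), the past $\gamma b$ acts like $\gamma$ on all continuations that do not go below their starting level. In particular, the weights $\pi(b)=P_\gamma[b]$ satisfy
$$\pi(bb')=\pi(b)\pi(b').$$

\begin{lemma}\label{blocks}
The weights $\pi$ form a probability distribution on the irreducible blocks. Under this distribution the duration has finite mean, and the mean displacement is a positive multiple of $v$.
\end{lemma}

\begin{proof}
Let $\delta=P_\gamma[D]$, which is positive by \eqref{escape}. For irreducible blocks $b_1,\dots,b_n$, consider the event that $X$ begins with $b_1\cdots b_n$ and then continues with a path in $D$. It is contained in $D$, and its $P_\gamma$-probability is $\delta\prod_i\pi(b_i)$. On this event, the ends of the $b_i$ are the first $n$ cut times of $X$. For fixed $n$, these events are therefore disjoint. Taking $n=1$ shows that the irreducible blocks have total weight at most one.

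Let $u_0=1$, and let $u_k$ be the total weight of all blocks of height $k$. By unique factorization, $(u_k)$ is the renewal sequence generated by the heights of the irreducible blocks.

Put $K=2R/(e\cdot v)$. Let $c>0$ be the least probability of making $R$ consecutive steps $e$ after a past with at most $K$ steps. Property (H) also holds under $P_\gamma$. So, for $j\geq R$,
$$u_{j+R}\geq c\,P_\gamma\big[T_j<\infty,\;T_j-T_{j-R}\leq K,\;e\cdot X_n\geq0\text{ for $n\leq T_j$}\big].$$
On $D$ we have
$$\frac1k\sum_{j=R}^k(T_j-T_{j-R})\leq\frac{RT_k}{k}\longrightarrow\frac K2\,.$$
Hence, on $D$, the levels $j$ with $T_j-T_{j-R}\leq K$ have lower density at least $1/2$. By Fatou's lemma,
$$\liminf_{k\to\infty}\frac1k\sum_{j\leq k}u_j\geq\frac{c\delta}{2}>0.$$
The elementary renewal theorem now shows that the irreducible blocks have total weight one and finite mean height.

It follows that, under $P_\gamma[\,\cdot\mid D]$, the walk is a concatenation of i.i.d.\ blocks with law $\pi$. Let $\sigma_n$ be its $n$-th cut time. Almost surely, $e\cdot X_{\sigma_n}/n$ converges to the mean height, and $X_{\sigma_n}/\sigma_n\to v$. So $\sigma_n/n$ has a finite limit, which must be the mean duration. The mean displacement is this limit times $v$.
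\end{proof}

\section{Opposite velocities and uniqueness}\label{opposite}

We now prove Theorem~\ref{UNI}. Let $d\geq3$, and suppose that $\V$ contains two vectors $v_+$ and $v_-$. By Theorem~\ref{LLN}\,a), they point in opposite directions. After applying a signed permutation to the rule, we may assume that $e_1\cdot v_+>0$. Let $\gamma_\pm$ and $\pi_\pm$ be the objects of Section~\ref{renewal} for the pairs $(v_\pm,\pm e_1)$.

The walk can travel with velocity $v_+$, turn around, and come back with velocity $v_-$ without meeting its trace. We shall see that such trajectories would have infinite total probability.

Let $(a_i)$ and $(b_i)$ be independent i.i.d.\ sequences with laws $\pi_+$ and $\pi_-$. Let $A=\cdots a_2a_1$ be the left-infinite path that ends at the origin, and let $B=b_1b_2\cdots$ start at the origin. Both paths lie in $\{x_1\leq0\}$, and we call $-x_1$ the \emph{depth} of $x$. The \emph{renewal depths} of $A$ are the sums $L(a_1)+\dots+L(a_i)$, $i\geq0$, and those of $B$ are defined likewise.

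Call $k$ a \emph{separator} if all of $k-R-1,\dots,k$ are renewal depths of both paths. Between these depths, both paths consist of unit blocks. Set $K_0=0$, and let $K_n$ be the first separator that is at least $K_{n-1}+R+1$. The $n$-th \emph{stage} consists of the portions $A^n$ and $B^n$ formed by the blocks between depths $K_{n-1}$ and $K_n$. Their endpoints at depth $K_n$ are denoted by $\alpha_n$ and $\beta_n$, and $\alpha_0=\beta_0=0$.

The heights have finite means and take the value one with positive probability. By the renewal theorem, the probability that $k$ is a separator thus has a positive limit as $k\to\infty$. Every separator lies in one of the intervals $[K_n,K_n+R]$. Whether $K_n=k$ is determined by the blocks between depths $0$ and $k$, so $(K_n)$ is itself a renewal process, and it has positive density. Hence $K_1$ is almost surely finite, $EK_1<\infty$, and the stages are i.i.d.\ up to translations.

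Write $\varphi(x)=(x_2,x_3)$, and define
$$S_n=\varphi(\beta_n-\alpha_n),\qquad Z_n=S_n-S_{n-1}.$$
Let $F_n$ be the set of all $z\in\Z^2$ for which there are sites $x\in A^n$ and $y\in B^n$ with
$$|x_1-y_1|\leq R\qquad\text{and}\qquad\|z+\varphi(y-\beta_{n-1})-\varphi(x-\alpha_{n-1})\|\leq R.$$
The pairs $(Z_n,F_n)$ are i.i.d. For $s\in\Z^2$, put $\bar s=(0,s_1,s_2,0,\dots,0)$. If $s+S_{n-1}\notin F_n$, then $B^n+\bar s$ stays at distance greater than $R$ from $A^n$. The quantity of interest is
$$g_n(s)=P\big[s+S_{m-1}\notin F_m\text{ for all $m\leq n$}\big].$$

\begin{lemma}\label{uturn}
For every $s\in\Z^2$, we have $\sum_ng_n(s)<\infty$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a fixed path that makes $R+1$ steps $e_1$, then moves by $\bar s$ without changing its first coordinate, and then makes $R+1$ steps $-e_1$.

Consider a value of the first $n$ stages that contributes to $g_n(s)$. It consists of blocks $a_1,\dots,a_i$ and $b_1,\dots,b_j$ with the same total height $k=K_n$, and its probability is
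$$W=\prod_{r\leq i}\pi_+(a_r)\prod_{r\leq j}\pi_-(b_r).$$
We associate with it the path
$$\zeta=a_i\cdots a_1\,\kappa\,b_1\cdots b_j\,(-e_1).$$
To compute $P_{\gamma_+}[\zeta]$, translate $\gamma_+\zeta$ so that $a_1$ ends at the origin. The part $a_i\cdots a_1$ is then $A'=A^1\cup\dots\cup A^n$, and the part $b_1\cdots b_j$ is $B'=(B^1\cup\dots\cup B^n)+\bar s$.

We first check that $A'$ and $B'$ are at distance greater than $R$. Suppose that $x\in A^m$ and $y\in B^{m'}+\bar s$ satisfy $\|x-y\|\leq R$. By assumption, $m\neq m'$. Say $m<m'$; the other case is symmetric. The depth of $y$ is at least $K_{m'-1}$, so the depth of $x$ lies in $[K_{m'-1}-R,K_{m'-1}]$. Since $K_{m'-1}$ is a separator, $x=\alpha_{m'-1}+te_1$ for some $t\geq0$. Then
$$\|y-\alpha_{m'-1}\|\leq\|y-x\|\leq R.$$
This is impossible, because $\alpha_{m'-1}\in A^{m'}$.

The depths in $B'$ lie in $[0,k]$. So a site of $B'$ is no closer to $\gamma_+$ than to $\alpha_n\in A'$, and no closer to the ascending part of $\kappa$ than to $0\in A'$. It is also at distance greater than $R$ from the hyperplane $\{x_1=R+1\}$. Thus $B'$ stays at distance greater than $R$ from the starting points of all earlier steps, except for the last $R$ steps of $\kappa$. Those steps form a copy of $\gamma_-$. By (L) and the properties of blocks,
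$$P_{\gamma_+}[\zeta]=c\,W,\qquad\text{where}\quad c=P_{\gamma_+}[\kappa]\;p(-e_1\,|\,\gamma_-)>0.$$

Now let $\zeta$ start at the origin again. Its first coordinate becomes negative for the first time at its last step. So distinct paths $\zeta$ define disjoint events, whatever the values of $n$. Moreover, $\zeta$ determines the data from which it was built. Its largest first coordinate is $k+R+1$, and its first visit to $\{x_1=k\}$ marks the start of $\kappa$. Unique factorization then recovers the blocks, and these determine $n$. Summing over all $n$ and all contributing values, we get $c\sum_ng_n(s)\leq1$.
\end{proof}

To contradict Lemma~\ref{uturn}, we need three properties of $(Z_1,F_1)$.

First, $EZ_1=0$. Indeed, by Lemma~\ref{blocks}, both $\alpha_n/K_n$ and $\beta_n/K_n$ converge almost surely to $-v_+/(e_1\cdot v_+)$. So $S_n/n\to0$ almost surely, and the converse of the strong law shows that $Z_1$ is integrable and centered.

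Second, $Z_1$ takes each of the values $(0,0)$, $(1,0)$ and $(0,1)$ with positive probability. For the first value, let the first stage consist of unit blocks. For the other two, replace $b_1$ by the irreducible block made of one step $e_2$ or $e_3$ followed by $R+1$ steps $-e_1$.

Third, $E\,\sharp F_1<\infty$. To see this, let $N_j^A$ and $N_j^B$ be the numbers of sites of $A$ and $B$ at depth $j$. Decompose according to the renewal depth from which a block extends downwards. Each depth is a renewal depth with probability at most one, so $EN_j^A$ and $EN_j^B$ are bounded by one plus the respective mean duration. A site belongs to at most two stages, and therefore
$$\sum_{n:\,K_n\leq N}\sharp F_n\leq2(2R+1)^2\sum_{j\leq N}\;\sum_{|j'-j|\leq R}N_j^AN_{j'}^B.$$
As $A$ and $B$ are independent, the right-hand side has expectation $O(N)$. The left-hand side, divided by $N$, converges almost surely to $E\,\sharp F_1/EK_1\in[0,\infty]$. By Fatou's lemma, this limit is finite.

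\begin{lemma}\label{avoid}
There is $s\in\Z^2$ with $\sum_ng_n(s)=\infty$.
\end{lemma}

\begin{proof}
Define
$$\rho_n=\sup_{z\in\Z^2}P[S_n=z],\qquad r_n=E\,\sharp\bigcup_{m\leq n}(F_m-S_{m-1}).$$
Since $S_n$ is independent of the later stages, we have for every $s$
\begin{equation}\label{hit}
P\big[s+S_{m-1}\in F_m\text{ for some $n<m\leq3n$}\big]\leq\rho_nr_{2n}.
\end{equation}

We claim that $\rho_nr_{2n}\to0$. Clearly $r_n\leq nE\,\sharp F_1$. Let $\chi$ be the characteristic function of $Z_1$, and let $\tilde Z=Z_1-Z_2$. Then
$$\rho_n\leq(2\pi)^{-2}\int_{[-\pi,\pi]^2}|\chi(t)|^n\,dt,\qquad1-|\chi(t)|^2=E\big[1-\cos(t\cdot\tilde Z)\big].$$
The variable $\tilde Z$ charges both coordinate vectors. Hence $1-|\chi(t)|^2\geq c\|t\|^2$ on $[-\pi,\pi]^2$, and $\rho_n=O(1/n)$. We distinguish two cases.

Suppose that $E\|Z_1\|^2=\infty$. For $\Lambda\geq1$, let $\Sigma_\Lambda=E[\tilde Z\tilde Z^{\mathsf T};\,\|\tilde Z\|\leq\Lambda]$. The smaller eigenvalue of this matrix is bounded away from zero, and its trace diverges as $\Lambda\to\infty$. So $\det\Sigma_\Lambda\to\infty$. For $\|t\|\leq1/\Lambda$ we have $1-|\chi(t)|^2\geq\frac14\,t\cdot\Sigma_\Lambda t$, while the remaining $t$ contribute an exponentially small amount to the integral. Thus $\limsup_nn\rho_n\leq C(\det\Sigma_\Lambda)^{-1/2}$ with an absolute constant $C$. Letting $\Lambda\to\infty$ gives $\rho_n=o(1/n)$.

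Suppose instead that $E\|Z_1\|^2<\infty$. A centered walk on $\Z^2$ with finite variance is recurrent, and the expected range of a recurrent walk up to time $n$ is $o(n)$; see \citet[Sections~4 and~8]{Spi}. For every finite set $\Gamma\subset\Z^2$,
$$r_n\leq\sharp\Gamma\cdot E\,\sharp\{S_0,\dots,S_{n-1}\}+nE\,\sharp(F_1\setminus\Gamma).$$
Letting first $n\to\infty$ and then $\Gamma\uparrow\Z^2$, we get $r_n=o(n)$. This proves the claim.

Choose $n_0$ such that $\rho_nr_{2n}\leq1/8$ for $n\geq n_0$. Conditioning on the first $n$ stages and applying \eqref{hit} to the later ones gives
$$g_{4n}(s)\geq g_{2n}(s)-\tfrac18\,g_n(s)\qquad\text{for $n\geq n_0$}.$$
We iterate this as in the proof of the Lov\'asz local lemma: if $g_{2n}(s)\geq\frac34g_n(s)$, then
$$g_{4n}(s)\geq\tfrac56\,g_{2n}(s)\geq\tfrac34\,g_{2n}(s).$$
Since $\sum_s(1-g_{2n_0}(s))=r_{2n_0}<\infty$, there is $s$ with $g_{2n_0}(s)\geq3/4$. For this $s$, induction yields $g_{2^jn_0}(s)\geq(3/4)^j$ for all $j\geq1$. As $g_n(s)$ is non-increasing in $n$,
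$$\sum_ng_n(s)\geq\sum_{j\geq1}2^{j-1}n_0\,(3/4)^j=\infty.\qedhere$$
\end{proof}

Lemmas~\ref{uturn} and~\ref{avoid} contradict each other. So $\V$ cannot have two elements, and Theorem~\ref{UNI} follows.

\end{document}
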